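\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Real}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\HH}{\mathbf H_3}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\Zp}{\overline{\mathbf Z}_p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\ord}{{\rm ord}}

\begin{document}
\title{Theta lifts and Galois representations for torsion classes on quaternion algebras over imaginary quadratic fields}
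\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be any quaternion division algebra over an imaginary quadratic field $F$ and let $p$ be an odd prime above which $D$ splits. We attach a two-dimensional Galois representation to every non-Eisenstein system of Hecke eigenvalues in the mod $p$ cohomology of the compact hyperbolic $3$-manifolds defined by $D$. The classes need not lift to characteristic zero, and $D$ need not be related to its Galois conjugate. Using a cohomological theta lift over $F$ we show that linking numbers of certain closed geodesics equal linking numbers of cycles for $\GL_4/F$, where Scholze's theorem applies. We further prove that these geodesics generate the relevant part of the homology.
\end{abstract}

\section{Introduction}
The first Galois representations for cusp forms on $\GL_2$ over an imaginary quadratic field $F$ were obtained from a theta lift, by Harris, Soudry and Taylor \cite{HST}, \cite{Ta}. Berger \cite{Be} studied the $p$-integrality of this lift by writing its Fourier coefficients as periods over the cycles of Kudla and Millson \cite{KM}. Much of the integral homology of an arithmetic hyperbolic $3$-manifold is torsion, however, and is not seen by automorphic forms. For $\GL_n$ over a CM field Scholze \cite{Sch} attached Galois representations to torsion classes as well (see also \cite{NT}).

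For a quaternion division algebra $D$ over $F$, classes in characteristic zero can be moved to $\GL_2$ by the Jacquet--Langlands correspondence. For torsion classes such a correspondence is a conjecture of Calegari and Venkatesh \cite{CV}, who proved comparisons between the orders of the homology groups. Scholze's method needs the group to be a Levi subgroup for a unitary Shimura variety, and for $D^*$ this requires an involution of the second kind. Most $D$ have none, and as far as we know no construction of Galois representations for their torsion classes has been published.

In this paper we give such a construction for all $D$. Theorem \ref{main} says that if $p$ is odd and prime to the discriminant of $D$, then for every non-Eisenstein mod $p$ eigensystem $\lambda$ of $D^*$, of any level and central character, there is a representation $\rho:G_F\to\GL_2(\overline\F_p)$ with
$$\det(X-\rho({\rm Frob}_v))=X^2-\lambda(T_v)X+q_v\lambda(S_v)$$
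at all good places $v$. Nothing is assumed about the multiplicity of $\lambda$ or the image of $\rho$.

A counterexample would be pure torsion, so the linking form would detect it. In Section \ref{stheta} we lift chains for orthogonal groups over $F$ to Dolbeault forms on a non-algebraic complex surface attached to $\SL_2/F$. Bianchi modular forms appear there as $1$-forms and can be multiplied. The lift of a pair of geodesics belonging to a biquadratic field is a sum of products of two CM forms of weight two. In Section \ref{sfourier} we show that each factor is also the lift of an \emph{integral} cycle for $\GL_2$, so that the product is the lift of an integral cycle for $\GL_4$. Section \ref{snonvan} shows that such pairs of geodesics suffice to detect the linking form. In Section \ref{sarith} we compare the two lifts and prove the theorem.

Several ingredients are adapted from earlier work. Our theta kernel is a version of that of \cite{KM}, built from the cohomology of an indefinite line bundle as in the work of Kallal and Venkatesh described in \cite{Ka}. Linking numbers occur as Fourier coefficients of theta series in \cite{FM}, and as limits of the kind used here in \cite{Ch1}, \cite{Ch2}. Cup products on non-algebraic flag domains were studied by Carayol \cite{Ca}. Section \ref{snonvan} uses Linnik's basic lemma (see \cite{ELMV}), lower bounds for dimensions of representations as in \cite{BG}, and auxiliary primes in the manner of \cite{TW} and of the horizontal measures of \cite{KN}.

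We do not treat $p=2$, primes $p$ dividing the discriminant of $D$, representations valued in the full Hecke algebra, or the behaviour of $\rho$ at bad places.

\section{Notation and terminology}

\subsection{Quaternion algebras}
Let $F\subset\C$ be an imaginary quadratic field with finite adeles $\A_f$, and write $q_v$ for the norm of a prime $v$. Let $D$ be a quaternion division algebra over $F$ and $G$ its group of elements of norm one. Let $p$ be an odd prime such that $D$ splits at all $v\mid p$. We fix an isomorphism $\overline\Q_p\cong\C$. Let $\OO$ be the ring of integers in a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.

For a neat compact open subgroup $K=\prod K_v\subset D^*(\A_f)$ put
$$S_K=D^*\backslash\HH\times D^*(\A_f)/K.$$
Let $S$ be a finite set of rational primes containing $2$, $3$, $p$ and those ramified in $F$, such that $K_v\cong\GL_2(\OO_v)$ outside $S$. Besides the usual Hecke operators $T_v,S_v$ we use the double coset $R_v=T_v^2S_v^{-1}-q_v-1$ of ${\rm diag}(\varpi_v,\varpi_v^{-1})$, which has degree $q_v^2+q_v$.

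We call a mod $p$ eigensystem $\lambda$ \emph{Eisenstein} if $\lambda(T_v)^2=4\lambda(S_v)$ for all but finitely many primes $v$ of degree one with $q_v\equiv1\bmod p$. An eigensystem belonging to an irreducible Galois representation is never Eisenstein.

\begin{thm}\label{main}
Let $\lambda$ be a non-Eisenstein system of Hecke eigenvalues in $H^*(S_K,\overline\F_p)$. Then there is a continuous semisimple representation $\rho:G_F\to\GL_2(\overline\F_p)$ such that, for every $v$ outside $S$, $\rho$ is unramified at $v$ and
\begin{equation}\label{charpoly}
\det(X-\rho({\rm Frob}_v))=X^2-\lambda(T_v)X+q_v\lambda(S_v).
\end{equation}
\end{thm}

\subsection{Hecke algebras}\label{hecke}
Fix a prime $\ell_0\notin S$. Call an eigensystem \emph{Galois} if some $\rho$ satisfies (\ref{charpoly}) for almost all $v$ and for all $v\mid\ell_0$. As $\ell_0$ is arbitrary and a semisimple $\rho$ is unique, it suffices to show that $\lambda$ is Galois. All auxiliary data will be chosen unramified at $\ell_0$. The letter $N$ denotes an integer prime to $\ell_0$, divisible by the primes of $S$ and by all levels in use. We replace it by a multiple when necessary.

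\begin{thm}[{\cite[Theorem 5.4.1]{Sch}}]\label{scholze}
Let $K'\subset\GL_n(\A_f)$ be a compact open subgroup which is maximal outside $N$. For every mod $p$ eigensystem in the cohomology of level $K'$, with coefficients in a lattice in an algebraic representation, there is a semisimple $r:G_F\to\GL_n(\overline\F_p)$, unramified outside $N$, whose characteristic polynomials of Frobenius are the Hecke polynomials.
\end{thm}

By the Hochschild--Serre spectral sequence the same holds for the Borel--Serre stratum of a parabolic subgroup (see \cite[\S4]{NT}).

The algebra $\T^N=\OO[T_v,S_v^{\pm1}:v\nmid N]$ is graded, through the determinant, by the ray class group modulo $N$. Let $\T_N$ be its part of degree zero. It acts by rational elements congruent to $1$ modulo $N$ and preserves connected components. A power of each homogeneous element lies in $\T_N$. Hence $\T^N$ is integral over $\T_N$, and two eigensystems which agree on $\T_N$ are twists of each other by a ray class character.

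\emph{From now on we assume that $\lambda$ is non-Eisenstein and not Galois}, and put $\fm=\ker(\lambda|_{\T_N})$. A finitely generated $\OO$-module with an action of $\T^N$ whose mod $p$ eigensystems are all Galois is then killed by an element of $\T_N\setminus\fm$.

\section{Theta lift}\label{stheta}

\subsection{A Dolbeault complex for $\SL_2/F$}
The group $\SL_2(\C)$ acts transitively on $\{(z,w)\in\mathbf P^1\times\mathbf P^1:z\ne\overline w\}$ by $g(z,w)=(gz,\overline gw)$. Let $\mathfrak b\subset\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ be the Borel subalgebra of the complexified Lie algebra which fixes $(i,i)$, and let $\chi_k$ be its character on a lowest weight vector of weight $(k,k)$. Let $\Pi$ be the space of smooth ${\rm SU}(2)$-finite functions on $\SL_2(\C)$ which are left invariant under some congruence subgroup and have moderate growth together with their derivatives. Put
$$\Omega^\bullet_k=C^\bullet(\mathfrak b,\SO(2);\Pi\otimes\chi_k^{-1}).$$
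Its elements are differential forms on $\SL_2(\C)/\SO(2)$, taken modulo $dz$ and $dw$, with automorphy factor $(cz+d)^k(\overline cw+\overline d)^k$. The wedge product adds weights. Both $\SL_2(\A_f)$ and, on forms of level $N$, the algebra $\T_N$ act; a rational matrix $g$ acts through $g/\sqrt{\det g}$.

\begin{lem}\label{H1}
Let $k\ge2$. Then $H^0(\Omega_k)=0$, and $H^1(\Omega_k)$ embeds equivariantly into the space of automorphic forms which have the infinitesimal character of ${\rm Sym}^{k-2}\otimes\overline{{\rm Sym}^{k-2}}$ and are highest weight vectors of weight $2k-2$ for ${\rm SU}(2)$. Every class in $H^1(\Omega_4)$ of level $N$ is killed by an element of $\T_N\setminus\fm$.
\end{lem}

\begin{proof}
Modulo $\mathfrak{so}(2)$ the algebra $\mathfrak b$ has a basis $Y,Y',A$, where $Y,Y'$ span the abelian nilradical, $Y$ is the lowering operator of $\mathfrak{su}(2)_\C$, and $A$ lies in the Cartan subalgebra. A $0$-cochain has $\SO(2)$-weight $2k$. The values of a $1$-cochain $\phi$ on $Y,Y',A$ have weights $2k-2,2k-2,2k$.

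The operator $Y$ is injective on vectors of positive weight, so $H^0=0$. If $\phi$ is closed and $\phi(Y)\in Y\Pi$, we may subtract a coboundary to get $\phi(Y)=0$. The cocycle relations then give $Y\phi(Y')=0$ and after that $Y\phi(A)=0$, so $\phi=0$. Thus the class of $\phi$ is determined by the component of $\phi(Y)$ in the ${\rm SU}(2)$-type of highest weight $2k-2$. The complex computes Ext groups from a Verma module, so Wigner's lemma gives the infinitesimal character.

For $k=4$ extend these automorphic forms by zero to $\GL_2$. They are sums of cohomological cusp forms and of Eisenstein series induced from algebraic Hecke characters, whose eigensystems are Galois.
\end{proof}

We restrict forms to the upper triangular subgroup, on which $z=b+i\zeta$ and $w=\overline b+i\overline\zeta$ with $b\in\C$, $\zeta\in\C^*$. Put $e(x)=\exp(2\pi ix)$ and $e_n=e(nz+\overline nw)$, so that $|e_n|=\exp(-4\pi{\rm Re}\,n\zeta)$. Then $\phi=\sum_{n\in F}\phi_n(\zeta)e_n$ with ordinary differential forms $\phi_n$ on $\C^*$, and $(d\phi)_n=d\phi_n$. For a $1$-form define
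$$a_n(\phi,R)=\int_{|\zeta|=R}\phi_n.$$
If $\phi$ is closed, this depends only on the class of $\phi$ and is written $a_n(\phi)$.

\subsection{The Schwartz form}
Let $(V,Q)$ be a quadratic space over $F$ of even dimension $m$. Let $\DD_V$ be the symmetric space of majorants $|x|^2$ of $V_\infty\cong\C^m$. We have $|x|^2\ge|Q(x)|$. For $Q(x)\ne0$ equality defines a submanifold $\DD_x$ of codimension $m-1$.

We use the Weil representation for the character $e(b+\overline b)$. At a base point of $\DD_V$ the \emph{Fock space} $\mathbf S$ consists of the polynomials times $\exp(-4\pi|x|^2)$. On the upper triangular subgroup, an equivariant form with values in $\mathbf S$ at the base point is $e_{Q(x)}$ times a form bounded by a polynomial times
\begin{equation}\label{decay}
\exp\bigl(-4\pi(|\zeta|\,|x|^2-{\rm Re}\,\zeta Q(x))\bigr).
\end{equation}
Let $V^-$ be the negative eigenspace of ${\rm Re}\,\zeta Q$ with respect to the majorant. It is a real bundle of rank $m$ over $\DD_V\times\C^*$. Let $\mathcal H_j$ be the space of polynomials on $V_\infty$ which are harmonic of degree $j$ both in $x$ and in $\overline x$.

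\begin{prop}\label{form}
There are closed $m$-forms $\varphi_V(P,x)$ on $\DD_V\times\SL_2(\C)/\SO(2)$ modulo $dz,dw$, linear in $P\in\mathcal H_j$, equivariant of weight $m/2+j$ and with values in $\mathbf S$ at the base point, with the following properties.
\begin{enumerate}
\item[(a)] On the upper triangular subgroup
$$\varphi_V(P,x)=e_{Q(x)}\,P\Bigl(\frac{\partial_u}{2\pi i}\Bigr)\Bigl[e((u,x))\,\tau\bigl(x+h(u,\zeta)\bigr)\Bigr]_{u=0}.$$
Here $u\in V\otimes_\Q\C$, the vector $h(u,\zeta)\in V_\infty$ is real linear in $u$, and $\tau$ is a closed $m$-form on $\DD_V\times\C^*\times V_\infty$ with the decay (\ref{decay}) and with integral $1$ along $V^-$.
\item[(b)] On $\DD_{V_1}\times\DD_{V_2}$ we have $\varphi_{V_1\oplus V_2}(P_1P_2)=\pm\varphi_{V_1}(P_1)\wedge\varphi_{V_2}(P_2)+d\beta$ for an equivariant form $\beta$ with values in $\mathbf S$.
\end{enumerate}
\end{prop}

\begin{proof}
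The function $E(x)=\exp(-4\pi{\rm Re}\,Q(x))$ is an eigenvector of $\mathfrak h=\mathfrak{so}(V_\infty)_\C\oplus\mathfrak b$ with character $\chi_{m/2}$. The operators $E\partial E^{-1}$, for constant vector fields $\partial$, form a Lagrangian subalgebra $\mathfrak n$ of the complexified Heisenberg algebra, normalized by $\mathfrak h$.

After division by $E$, the complex $C^\bullet(\mathfrak n,\mathbf S)$ is the de Rham complex of polynomial forms times $\exp(-8\pi|x^-|^2)$. Its cohomology is $\C$ in degree $m$, by integration over $V^-$. An element $X\in\mathfrak h$ acts as $\chi_{m/2}(X)+\sum y_in_i$ with $n_i\in\mathfrak n$ and $y_i$ in the Heisenberg algebra. By Cartan's homotopy formula it acts on the cohomology by $\chi_{m/2}(X)$. The Hochschild--Serre spectral sequence therefore gives
$$H^m\bigl(\mathfrak h\ltimes\mathfrak n,\SO(m)\times\SO(2);\mathbf S\otimes\chi_{m/2}^{-1}\bigr)=\C.$$
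Choose a cocycle with integral $1$. The same computation applies with $\SO(V_1)\times\SO(V_2)$ in place of $\SO(V)$, so the cocycle is multiplicative up to sign and a coboundary.

The cocycle is an invariant closed form on the homogeneous space of the Jacobi group, modulo the holomorphic differentials $dz,dw,du$. Upper triangular matrices, $\SO(V_\infty)$ and the Heisenberg group act on functions of $x$ by affine substitutions and by multiplications. They carry $E$ to multiples of $e_{Q(x)}e((u,x))$. So the form equals $e_{Q(x)}e((u,x))\tau(x+h)$, where $h$ is the translation and $\tau$ is the cocycle divided by $E$.

The coordinate $u$ transforms linearly, by $(cz+d)^{-1}$ and $(\overline cw+\overline d)^{-1}$ on its two halves. Hence the differential ideal $(\overline u,d\overline u)$ is invariant, and modulo this ideal the Taylor coefficients in $u$ are closed forms. The remaining automorphy factor is the exponential of a combination of the two quadratic forms in $u$. It does not affect $P(\partial_u)$ at $u=0$, because $P$ is harmonic. So the formula in (a) defines the required forms, and (b) follows.
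\end{proof}

\subsection{Lifts of chains}\label{chains}
A \emph{weighted chain} is a finite sum $W=\sum\sigma\otimes P\otimes\varphi$, taken modulo rational isometries, where $\sigma$ is a chain in $\DD_V$ and $\varphi\in S(V(\A_f))$. Put
$$\theta(W)=\sum\ \sum_{x\in V(F)}\varphi(x)\int_\sigma\varphi_V(P,x)\ \in\ \Omega^{m-\dim W}_{m/2+j}.$$
Then $d\theta(W)=\pm\theta(\partial W)$. A chain on an adelic locally symmetric space of level $K'$ and a $K'$-invariant $\varphi$ give a weighted chain by $\sigma\times g\mapsto\sigma\otimes g\varphi$. Apart from binary spaces we need two cases.

The first is $V=D$ or $M_2(F)$ with the norm form. Here $\DD_V=\HH\times\HH$. Eichler's commutation relation for the similitude lift (cf.\ \cite{HK}, \cite{Ra}) says that $t\theta(W)=\theta(tW)$ for $t\in\T_N$ acting on the first factor.

The second is $V_n=F^n\oplus(F^n)^\vee$ with $Q(x,y)=y(x)$, for $n=2,4$ and $P=1$. We use chains in $\GL_n(\C)/{\rm U}(n)\subset\DD_{V_n}$ which are invariant under the centre $\Real_{>0}$. Note that $V_4=V_2\oplus V_2$, and that $V_2=M_2(F)$ with $\GL_2(\C)/{\rm U}(2)=\HH\times\{\infty,0\}$. We allow the following non-compact terms $\sigma\otimes\varphi$.
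\begin{enumerate}
\item[(i)] $\sigma$ is compact modulo the centre, and $\varphi$ vanishes when $x=0$ or $y=0$.
\item[(ii)] $n=4$ and $\sigma$ is a cylinder $E\cdot\{{\rm diag}(s_1,s_1,s_2,s_2):s_1\ge s_2>0\}$, where $E$ is a compact chain in the upper triangular parabolic subgroup of type $(2,2)$, and $\varphi$ vanishes when $x_2=0$ or $y_1=0$. The same is allowed for the opposite parabolic subgroup.
\end{enumerate}
In both cases the majorant of a rational vector in the support of $\varphi$ is $\gg\max s_i^{\pm2}$, with $s_1=s_2$ in case (i). So all integrals converge rapidly and Stokes' theorem applies.

The unramified correspondence for the pair $(\GL_2,\GL_4)$ (see \cite{Ho}, \cite{Ra}) gives a surjection $\tilde t\mapsto t$ from the Hecke algebra of $\GL_4$ outside $N$ onto $\T^N$, with $t\theta(W)=\theta(\tilde tW)$ whenever $t\in\T_N$. Up to duality and a cyclotomic twist it sends the Hecke polynomial to
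\begin{equation}\label{satake}
(X^2-T_vX+q_vS_v)(X-1)(X-q_v).
\end{equation}

\section{Fourier expansion}\label{sfourier}

\subsection{Fourier coefficients}
For $n\ne0$ let $Z(n)$ be the cycle formed by the $\DD_x$ with $Q(x)=n$, weighted by $\varphi(x)P(x)$.

\begin{lem}\label{thom}
Let $W$ be a weighted chain of dimension $m-1$ whose boundary does not meet $Z(n)$. Then, for $W$ in general position,
$$\lim_{R\to\infty}a_n(\theta(W),R)=W\cdot Z(n):=\sum\sum_{Q(x)=n}\varphi(x)P(x)\,(\sigma\cdot\DD_x).$$
\end{lem}

\begin{proof}
By (\ref{decay}) only the region $|x|^2\le|n|+1$ contributes to the limit. It involves finitely many $x$ and a compact part of $W$. Over $\DD_V\times\{|\zeta|=R\}$ the component $x^-$ is a section of $V^-$ which vanishes, transversally, exactly on $\DD_x\times\{n\zeta>0\}$. Increasing $R$ dilates this section. So the integral of the Thom form $\tau(x)$ tends to the intersection number. As $\tau$ is closed, the derivatives of this integral with respect to the translation $h$ are integrals over $\partial W$. They tend to zero by (\ref{decay}). Now apply Proposition \ref{form}(a).
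\end{proof}

\subsection{CM forms as lifts from $\GL_2$}\label{cm}
Fix a prime $\ell\notin S\cup\{\ell_0\}$ which splits in $F$ as $\fl\overline\fl$. Call a Schwartz function \emph{regular} if $\ord_\fl Q<0\le\ord_{\overline\fl}Q$ on its support.

Let $L=F(\sqrt d)$ with $d$ a positive integer, and assume that $p$ splits and $\ell$ is inert in $\Q(\sqrt d)$. Let $T$ be the norm one torus of $L/F$, acting on $V=(L,a\Nm)$ for some $a\in F^*$. If $\sigma_1,\sigma_2$ are the $F$-embeddings of $L$ in $\C$, put $P_L=\sigma_1\overline\sigma_2\in\mathcal H_1$. Let $U=\prod U_v\subset T(\A_f)$ be a compact open subgroup such that $\Gamma_U=T(F)\cap U$ is torsion-free and real. Then $\Gamma_U$ fixes $P_L$ and acts on $\DD_V=\Real$ by translations. Put $A_U=T(F)\backslash T(\A_f)/U$. For a character $\mu$ of $T(\A_f)/U$ with $\mu|_{T(F)}=P_L^{-1}$ and a $U$-invariant $\varphi$ define
$$C(\mu,\varphi)=\sum_{s\in A_U}\mu(s)\,[\Gamma_U\backslash\Real]\otimes P_L\otimes s\varphi.$$

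\begin{prop}\label{realize}
Assume that $\mu$ is non-trivial on the pro-$\ell$ part of $T(F_\fl)$, and that $\varphi$ is regular, $\Zp$-valued and supported on $p$-integral elements. For infinitely many primes $\fq$ of degree one there is a cycle $C'=\sum_i(\Sigma_i\times\Real_{>0})\otimes\varphi_i$ for $V_2$ with the following properties.
\begin{enumerate}
\item[(a)] Each $\Sigma_i$ is a compact $2$-cycle with coefficients in $\Zp$ for a congruence subgroup $\Gamma_i\subset\SL_2(F)$ whose closure at $\fl$ is pro-$\ell$. The function $\varphi_i$ is $\Gamma_i$-invariant, regular and $\Zp$-valued.
\item[(b)] The forms $\theta(C(\mu,\varphi))$ and $\theta(C')$ in $\Omega^1_2$ have the same coefficients $a_n$, and their classes correspond to cusp forms under Lemma \ref{H1}.
\item[(c)] Each $\varphi_i$ is killed by the idempotent $e_\fq$ of the central subgroup $1+\fq\OO_\fq$.
\end{enumerate}
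The same primes $\fq$ can be used for any finite set of pairs $(\mu,\varphi)$. If the data are unramified at $\ell_0$, then so is $C'$.
\end{prop}

\begin{proof}
Since $\OO_F^*$ is finite, $\mu^{-1}$ extends to a smooth character $\tilde\mu$ of the finite ideles of $L$ which equals $P_L$ on $L^*$. Its values on integral ideles are algebraic integers, and its values away from $p$ are $p$-adic units. We may assume $\varphi=\prod\varphi_v$. Lemma \ref{thom} gives, up to a fixed sign,
$$a_n(\theta(C(\mu,\varphi)))=\prod_vk_v(n/a),\qquad k_v(y)=\sum_{x\in L_v^*/U_v,\ \Nm\,x=y}\tilde\mu(x)\varphi_v(x).$$

\emph{Reduction to newforms.} For a Hecke character $\psi$ of $F$ of finite order, let $b_\psi$ be the system of Hecke eigenvalues of the weight two Bianchi newform induced from $\tilde\mu\cdot(\psi\circ\Nm)$. For an idele $y$ we have $b_\psi(ny)=\psi(y)\prod_vk_{\psi,v}(ny_v)$, where $k_{\psi,v}$ is $\psi_v^{-1}$ times the local factor of $b_\psi$. It depends only on $\psi|_{\OO_v^*}$. These restrictions can be prescribed at all $v\ne\fl$, because $\OO_F^*$ embeds in $\OO_\fl^*$. At almost all $v$ we have $k_v=k_{1,v}$.

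We claim that every $k_v$ is a $\Zp$-combination of multiplicative translates of the $k_{\psi,v}$, cut off by characteristic functions of compact open sets. This is clear for integral functions of compact support in $F_v^*$, and so for $v=\fl$. It remains to match the germ of $k_v$ at $0$.

If $L_v$ is a field with quadratic character $\eta$, the germ vanishes unless $\tilde\mu_v=\alpha\circ\Nm$. It is then an integral multiple of $\alpha(1+\eta)/2$. This is the germ of a $k_{\psi,v}$ if $L_v$ is unramified. If $L_v$ is ramified, both $\alpha$ and $\alpha\eta$ are such germs.

If $L_v$ is split and $\tilde\mu_v=(\alpha,\alpha')$, write $\varphi_v$ as a combination of characteristic functions of products of discs. Those centred at $(0,0)$ contribute $0$ if $\alpha/\alpha'$ is ramified, and otherwise integral multiples of translates of a $k_{\psi,v}$. The others contribute functions of compact support and integral multiples of translates of $\alpha1_{\OO_v}$ and $\alpha'1_{\OO_v}$. Finally, $\alpha1_{\OO_v}$ equals $k_{\psi,v}$ or $k_{\psi,v}(y)-\alpha'(\varpi_v)k_{\psi,v}(y/\varpi_v)$ when $\psi=\alpha^{-1}$ on $\OO_v^*$, and similarly for $\alpha'$. This proves the claim.

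A cut-off is achieved by multiplying the Schwartz function by a function of $Q$, and this also makes it regular. So it suffices to realize the sequences $n\mapsto b_\psi(ny)$.

\emph{Modular symbols.} Normalize the modular symbol of the newform to be integral and non-zero modulo the maximal ideal. Let $\Sigma_0$ be a component with non-zero reduction. The Hecke operator of the ideal $(ny)$ relates $\Sigma_0$ to a component $\Sigma_1$ independent of $n$. It is a sum over the matrices of determinant $n$ in a compact open set $\Delta\subset M_2(\A_f)$. By Poincar\'e duality $\Sigma_1$ is a compact $2$-cycle. Its level is divisible by $\fl^2$, so it satisfies (a). By Lemma \ref{thom} the cycle $(\Sigma_1\times\{\infty,x\})\otimes1_\Delta$ has, within any regular cut-off, the coefficients
$$\pm\,b_\psi(ny)\,\Sigma_0\{\infty,x\}.$$
Translating $x$ to $0$ turns it into a cycle $(\Sigma_1\times\Real_{>0})\otimes\varphi_x$ for $V_2$. The class of its lift has the $R_v$-eigenvalues of the newform. Since $\mu^2\ne1$ these do not occur for Eisenstein series, so the class is cuspidal. The lift of $C(\mu,\varphi)$ is a binary theta series with non-trivial character, hence also cuspidal.

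We now choose $x$, by a variant of an argument of Ash and Stevens \cite{AS}. Take $u\in T(F_\fl)$ such that $\mu(u)\ne1$ has $\ell$-power order. Let $\fq$ be a prime whose Frobenius agrees with the inertia element $u$ in a sufficiently large abelian extension of $L$. As $u$ has norm one, $\fq$ splits in any given ray class field of $F$. Hence $R_\fq-\deg R_\fq$ kills boundary symbols and congruence homomorphisms to $\overline\F_p$. The two Satake parameters at $\fq$ are distinct modulo $p$, so it acts on $\Sigma_0$ by a unit.

Let $b\in F$ have $\ord_\fq b=-1$ and be integral elsewhere and highly divisible at the bad primes. Suppose that $\Sigma_0\{\infty,x+b\}\equiv\Sigma_0\{\infty,x\}$ for all $\ell_0$-integral $x$ with $\ord_\fq x\le-2$. Put $x=\gamma\infty$ for $\gamma$ in a small congruence subgroup of level prime to $\ell_0$. The $\gamma$ with lower left entry prime to $\ell_0$ generate this subgroup. So the homomorphism $\gamma\mapsto\Sigma_0\{\infty,\gamma\infty\}$ is, after reduction and up to congruence homomorphisms, invariant under $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\SL_2(\OO_\fq)$. These generate $\SL_2(F_\fq)$. Then $(R_\fq-\deg R_\fq)^3$ kills the reduction of $\Sigma_0$, a contradiction.

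So for some such $x$ a unit multiple of $\varphi_{x+b}-\varphi_x$ gives the required coefficients. We have $\varphi_{x+b}=z^{\pm1}\varphi_x$ for the central element $z=\sqrt{1+b/x}\in1+\fq\OO_\fq$. This proves (c).
\end{proof}

\subsection{Products}
\begin{defn}
A form $\beta\in\Omega^1_4$ is \emph{negligible} if $a_1(t\beta,R)\to0$ as $R\to\infty$ for all $t\in\T_N$. We write $\phi\sim\phi'$ if $\phi-\phi'=d\beta$ with $\beta$ negligible.
\end{defn}

Let $n$ be a unit at $\ell$. Suppose that $n=n_1+n_2$ with $\ord_\fl n_1<0\le\ord_{\overline\fl}n_1$. Then $n_1/n$ does not lie in $\Q=F\cap\Real$. So for $n_1$ in a fixed lattice
\begin{equation}\label{triangle}
|n_1|+|n_2|-|n|\gg1+|n_1|.
\end{equation}
In particular, a product of two cycles with regular weights does not meet $Z(1)$, and neither do its Hecke translates.

\begin{lem}\label{product}
(a) Let $C_1,C_2$ both be cycles $C(\mu,\varphi)$, or both be cycles $C'$, as in Proposition \ref{realize}. Then $\theta(C_1\times C_2)\sim\pm\theta(C_1)\wedge\theta(C_2)$.

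(b) If $(f,f')$ and $(g,g')$ are pairs of forms as in Proposition \ref{realize}(b), then $f\wedge g\sim f'\wedge g'$.
\end{lem}

\begin{proof}
The hypotheses we use are stable under $\SL_2(\A_f^N)$. So it suffices in each case to show that $a_n(\beta,R)\to0$ for all $\ell$-units $n$. Part (a) follows from Proposition \ref{form}(b), (\ref{decay}) and (\ref{triangle}).

For (b), the cusp forms in Lemma \ref{H1} for $k=2$ all have the same archimedean component, the unique infinite-dimensional unitary representation with trivial infinitesimal character. Its $H^1$ has dimension at most one by the proof of that lemma. By uniqueness of Whittaker functionals, $a_n$ of a cuspidal class is a constant times the $n$-th Fourier coefficient of the cusp form. The constants for the different $n\neq0$ are related by the diagonal torus. They are non-zero, since we have just exhibited cuspidal classes with some $a_n\ne0$. Hence $f-f'=d\alpha$ for a function $\alpha\in\Omega^0_2$, which is unique by Lemma \ref{H1}.

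By (\ref{decay}), for $|\zeta|\ge1$ the coefficients $f_n,f'_n,g_n,g'_n$ are
\begin{equation}\label{sharp}
\ll|n\zeta|^{O(1)}\exp\bigl(-4\pi(|n\zeta|-{\rm Re}\,n\zeta)\bigr).
\end{equation}
The regularity condition on the indices $n$ is cut out by unipotent translations at $\ell$, so by uniqueness $\alpha$ satisfies it too. Moderate growth forces $\alpha_n\to0$ along the ray $n\zeta<0$. Integrate $d\alpha_n=f_n-f_n'$ inwards along this ray and then around a circle. This shows that $\alpha_n$ also satisfies (\ref{sharp}). By (\ref{triangle}) the form $\alpha g$ is negligible, so $f\wedge g\sim f'\wedge g$. In the same way $f'\wedge g\sim f'\wedge g'$.
\end{proof}

\section{Non-vanishing}\label{snonvan}

\subsection{Choice of level and coefficients}\label{level}
Enlarge $S$ by a new prime $q_0\ne\ell_0$. Choose a squarefree integer $s_0>0$ which is divisible by $q_0$, is a square in $\Z_p^*$, and is a non-square in $F_v$ for all $v\nmid p$ above $S$. Fix a maximal order $\OO_D$ adapted to a component of $S_K$ on which $\fm$ occurs. For $v$ above $S$ fix an embedding $F_v[X]/(X^2-s_0)\to D_v$ taking integers to integers. For $v\mid p$ we take $X\mapsto{\rm diag}(\sqrt{s_0},-\sqrt{s_0})$ with one choice of $\sqrt{s_0}\in\Z_p$.

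Let $N_0$ be a high power of the product of the primes in $S$, and $K_1\subset G(\A_f)$ the principal congruence subgroup of level $N_0$. Let $K_0$ be generated by $K_1$, by the principal congruence subgroups of level $v$ for $v\mid p$, and by the $p$-Sylow subgroups of the chosen norm one tori at the other $v$ above $S$. Then $K_0/K_1$ is a $p$-group. The groups $\Gamma_i=G(F)\cap K_i$ are torsion-free, by the condition at $q_0$.

Let $M=\mathfrak{sl}_2(\OO)\otimes\mathfrak{sl}_2(\OO)$, with $\SL_2(\OO_F\otimes\Z_p)$ acting through the two embeddings of $F$. It is self-dual, and $K_0$ acts trivially on $M/\varpi$. In terms of the standard basis $X^+,X^0,X^-$ put
$$m=X^-\otimes X^+,\qquad m'=X^0\otimes X^0.$$
The vector $m$ generates $M$ under $\SL_2(\Z_p)$. Indeed, a form of bidegree $(2,2)$ which vanishes on all pairs of distinct points of $\mathbf P^1(\F_p)$ is zero.

Eigensystems in degrees $0$ and $3$ are Galois. So are those in characteristic zero, by Jacquet--Langlands and Theorem \ref{scholze}. Using Poincar\'e duality and Hochschild--Serre we find that
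$$H=H_1(\Gamma_0,M)_\fm$$
is finite, that $H/\varpi=H_1(\Gamma_0,k)_\fm\otimes M$ is non-zero, and that it is a quotient of $H_1(\Gamma_1,k)\otimes M$. The linking form $\lk$ on $H$ is perfect and $\T_N$ is self-adjoint for it. We enlarge $N$ until neither $H$ nor the image $\T$ of $\T_N$ in ${\rm End}(H)$ changes any more.

Since $\lambda$ is not Eisenstein, there are primes $\fl,\fl'$ of degree one, above distinct primes $\ell,\ell'\equiv1\bmod p$ not dividing $N\ell_0$, at which $\lambda(R_v)\ne\deg R_v$. We fix them.

\subsection{A spectral estimate}
Let $\eta:\Gamma_1\to\F_p$ be a homomorphism which is not killed by any power of $R_\fl-\deg R_\fl$. Each vertex $x$ of the tree at $\fl$ at even distance from the origin gives a conjugate $\eta_x$ of $\eta$. For even $r$ call two vertices at distance $r$ \emph{siblings} if they have a common neighbour. Let $\Gamma(r)\subset\Gamma_1$ be the subgroup of level $\fl^r$. Let $E_r\subset{\rm Hom}(\Gamma(r),\F_p)$ be spanned by the $\eta_x-\eta_{x'}$ for siblings $x,x'$, and let $\Lambda_r$ be the common kernel of $E_r$. It is normal in $\Gamma_1$. For $a\in\Gamma(r)/\Lambda_r$ put
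$$\nu_t(a)=\int_{\Gamma(r)\backslash\HH}\sum_{\gamma\in a}p_t(z,\gamma z)\,dz,$$
where $p_t=(4\pi t)^{-3/2}\frac{\varrho}{\sinh\varrho}e^{-t-\varrho^2/4t}$ is the heat kernel at distance $\varrho$.

\begin{lem}\label{heat}
There is $\delta>0$ such that $\nu_t(0)\ll_A\ell^{4r}e^{-\delta t}$ for every $A$ and all $1\le t\le Ar$.
\end{lem}

\begin{proof}
\emph{Step 1.} View homomorphisms to $\F_p$ as unitary characters. Call such a character $\epsilon$-\emph{small} if on some congruence cover its flat line bundle has a section $s\ne0$ with $\|\nabla s\|\le\epsilon\|s\|$. This notion is invariant under $G(F)$-conjugation.

Congruence covers have a uniform spectral gap, by Jacquet--Langlands and \cite{GJ}. So if $\|s\|=1$ for the probability measure, then $|s|$ is within $O(\epsilon)$ of $1$ in $L^2$. We may replace $s$ by $s/\max(1,|s|)$, which does not increase the gradient. Multiplying sections shows that sums and differences of two $\epsilon$-small characters are $O(\epsilon)$-small.

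In the same way, for two such sections of one bundle the function $s_1\overline s_2$ is close to a constant of modulus one. So they are not orthogonal, and the lowest eigenvalue is simple when $\epsilon$ is small. The deck group of a normal congruence cover then acts on the eigenline by one of finitely many congruence characters. Consequently a character which is $\epsilon$-small for all $\epsilon$ is a congruence character.

\emph{Step 2.} For each vertex $y$ at distance $r-1$ choose two distinct children and let $\psi_y\in E_r$ be the corresponding difference. It is not a congruence character. Otherwise $\eta$ would be $G(F_\fl)$-invariant up to congruence characters, and $(R_\fl-\deg R_\fl)^2$ would kill it.

For $y\ne y'$ there is a unipotent $h\in G(F_\fl)$ which fixes the children of $y'$ and permutes those of $y$ cyclically. Then $(h-1)(\psi_y-\psi_{y'})=(h-1)\psi_y$. This is not a congruence character, because $\psi_y$ has average zero under $h$ and $\ell\ne p$. Up to conjugation it lies in a finite set independent of $r$. By Step 1 there is $\epsilon_0>0$, independent of $r$, such that the set $B\subset E_r$ of $\epsilon_0$-small characters has pairwise disjoint translates $B+\psi_y$. So $B$ has density $O(\ell^{-r})$.

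\emph{Step 3.} The Fourier transform $\hat\nu_t(\psi)$ is the trace of the heat operator twisted by $\psi$. It is positive and decreasing in $t$, and satisfies $\hat\nu_{jt}\le\hat\nu_t^{\,j}$ and $\hat\nu_1\ll\ell^{3r}$. Put $t_1=Cr$ with $C$ a large constant. Then $1\le\hat\nu_{t_1}(0)\le2$, and $\hat\nu_{t_1}\le\ell^{-r}$ outside $B$. Hence $\nu_{t_1}(0)\ll\ell^{-r}$.

Let $a$ be a random element with law proportional to $\nu_{t_1}$. This law is invariant under $\Gamma_1/\Gamma(r)=\SL_2(\Z/\ell^r)$. The subgroup $\Gamma(r-1)$ has no invariants in $E_r$ or in its dual. So after extending scalars every non-zero submodule of the dual contains a faithful character of the upper unipotent group, together with its conjugates under the diagonal torus. It therefore has dimension $\gg\ell^r$. Thus the orbit of any $a\ne0$ contains $\gg\ell^r$ independent vectors. Averaging over the group gives, for any subspace $W$,
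$${\rm Prob}(a\in W)\ll(1+\dim W)\,\ell^{-r}.$$

Take independent copies $a_{i,s}$ of $a$ for $1\le i\le j$ and $1\le s\le\ell^{r/2}$. Let $b$ be the dimension of their space of linear relations. Exposing them one at a time shows that $2^b$ has expectation $O_j(1)$. A space of dimension $b$ contains at most $2^b$ vectors with entries in $\{0,1\}$. So at most $2^b$ of the $\ell^{rj/2}$ sums $\sum_ia_{i,s_i}$ vanish, and
$$\nu_{jt_1}(0)\le\nu_{t_1}^{*j}(0)\ll_j\ell^{-rj/2}.$$
The lemma follows with $\delta=(\log\ell)/2C$.
\end{proof}

\subsection{Geodesics of a biquadratic field}
Consider fields $L=F(\sqrt d)$ with $d>0$ which are inert above $\ell\ell'$ and unramified above $\ell_0$. We embed them in $D$ so that $\OO_L\subset\OO_D$ and so that the embedding above $S$ is $K_1$-conjugate to the fixed one. We conjugate $m,m'$ accordingly, which does not change them modulo $\varpi$. For a suitable numbering of $\sigma_1,\sigma_2$ the group $T(F)$ acts on $m$ by $P_L^{-2}$, and it fixes $m'$.

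Let $U\subset T(\A_f)\cap K_0$ be the subgroup of elements congruent to $1$ modulo $(\fl\fl')^r$. Its index in the maximal compact subgroup of $T(\A_f)$ is prime to $p$. The group $\Gamma_U$ is real, since for $\gamma\in\Gamma_U$ the root of unity $\sigma_1(\gamma)/\overline{\sigma_1(\gamma)}$ is $1$ modulo $q_0$.

Let $\xi=\kappa g_1K_0-\kappa g_2K_0$, where $\kappa\in\SL_2(\Z_p)$ and $g_1,g_2\in G(F_\fl)$ represent siblings at distance $r$. Define $\xi'$ in the same way at $\fl'$. Let $\chi,\chi'$ be functions on $T(\A_f)/U$ which transform under $T(F)$ by $P_L^{-2}$ and $1$ respectively. We require them to be $\Zp$-valued on elements with unit $p$-component, which is automatic for characters. With $\Real\subset\HH$ the axis of $T$, put
$$c(\chi,\xi)=\sum_{s\in A_U}\chi(s)\,[\Gamma_U\backslash\Real]\otimes s\xi\otimes m,$$
and define $c'(\chi',\xi')$ in the same way with $m'$. These are integral cycles on $\Gamma_0\backslash\HH=G(F)\backslash\HH\times G(\A_f)/K_0$.

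\begin{prop}\label{generate}
For all large even $r$ there is such a field $L$, with $\log|A_U|\ll r$, for which the classes $c(\chi,\xi)$ with $\OO$-valued $\chi$ generate the $\T$-module $H$, and some $c'(\chi',\xi')$ has non-zero image in $H$.
\end{prop}

\begin{proof}
Put $N_r=N_0(\ell\ell')^r$ and $X=N_r^A$, where $A$ is a large constant chosen below. Consider the integers $s\in[X/N_r^2,2X/N_r^2]$ with $s\equiv s_0\bmod N_0$ which are non-residues modulo $\ell$ and $\ell'$, and for which $d=s(N_r^2s+4)$ is prime to $\ell_0$ and squarefree outside $S$. By the squarefree sieve there are $\gg X/N_r^2$ of them. The field $L=F(\sqrt d)$ contains a root $y$ of $y^2=N_rsy+s$. The unit $\varepsilon=1+N_ry$ has norm $1$ and trace $2+N_r^2s\asymp X$.

The field $L$ embeds in $D$, and any embedding is conjugate to one with the required local behaviour by an element of $D^*(\A_f)$. Since $L/F$ ramifies outside $S$, this element can be taken of norm one. Strong approximation then gives an embedding as required.

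Write $t\in T(\A_f)$ as $\gamma_tk_t$ with $\gamma_t\in G(F)$ and $k_t\in K_1$. The elements $\gamma_t^{-1}\varepsilon\gamma_t\in\Gamma(r)$ fall into $|T(F)\backslash T(\A_f)/(T(\A_f)\cap K_1)|$ conjugacy classes of $\Gamma_1$. The regulator of $L$ is $O(\log X)$, so by genus theory and the Brauer--Siegel theorem this number is $d^{1+o(1)}$.

Let $\eta$ be as in Lemma \ref{heat}. Call $s$ \emph{bad} if all these elements lie in $\Lambda_r$. We claim that for $A$ large the proportion of bad $s$ tends to $0$ as $r\to\infty$.

The claim implies the proposition. There are finitely many non-zero functionals $H/\fm H\to k$. For each of them and a suitable $\kappa$, evaluation on $\gamma\otimes\kappa m$ followed by a linear map $k\to\F_p$ gives such an $\eta$. We may take $t$ trivial above $S$. The values of the generators of $E_r$ on $\gamma_t^{-1}\varepsilon\gamma_t$ then come from multiples of classes $c(\chi,\xi)$. Choose $s$ which is bad for none of these $\eta$, nor for one further $\eta$ formed with $m'$ and $\fl'$, and apply Nakayama's lemma.

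To prove the claim, fix an integer $j\ge4/\delta$ and put $\epsilon=1/(9j)$. Take $A$ so large that the bounded powers of $N_r$ below are absorbed by $X^\epsilon$. Write $\|\gamma\|$ for the operator norm, so that $\Gamma_1$ has $\asymp Y^4$ elements of norm at most $Y$. Suppose that a positive proportion of the $s$ is bad. From each conjugacy class choose an element whose axis meets a fixed compact set. We obtain a set $\mathcal R\subset\Lambda_r$ of at least $X^{3-\epsilon}$ pairwise non-conjugate elements of norm $\asymp X$.

Call $\gamma,\gamma'\in\mathcal R$ \emph{close} if $\gamma^{-1}\gamma'$ or $\gamma\gamma'^{-1}$ has norm $\ll X^{1/2}$. We show that there are $\ll X^{3+\epsilon}$ close pairs. Each $\gamma$ commutes with $O(\log X)$ elements of $\mathcal R$. A non-commuting pair is determined up to $D^*$-conjugacy by the traces of $\gamma,\gamma',\gamma^{-1}\gamma'$. The first two are rational integers of size $X$, and the third is an element of $\OO_F$ of size $O(X^{1/2})$. This gives $O(X^3)$ triples.

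For each triple the number of $\Gamma_1$-classes of pairs is $\ll$ the number of maximal orders containing $\gamma$ and $\gamma'$. Put $\Delta={\rm tr}[\gamma,\gamma']-2$. It is non-zero because $D$ is a division algebra, and $|\Delta|\le X^{O(1)}$. At a split place $v$ the common fixed subtree has diameter at most $\ord_v\Delta$. For $v\nmid N_r$ it lies in a line, because $\OO_v[\gamma]$ is the maximal order of $L_v$. For $v\mid N_r$ it lies within distance $\ord_vN_r+O(1)$ of a line. So the number of orders is at most $N_r^{O(1)}$ times the number of divisors of $\Delta$. This proves the bound.

After discarding a negligible part of $\mathcal R$, each element is close to at most $X^{3\epsilon}$ others. Write each $\gamma\in\mathcal R$ as $abc^{-1}$ in $\Gamma_1$ with $\|a\|,\|c\|\ll X^{1/4}$ and $\|b\|\ll X^{1/2}$. Regard $\gamma$ as an edge from $a$ to $c$ in a bipartite graph with $O(X)$ vertices. By convexity this graph has $\gg|\mathcal R|^{2j}X^{1-2j}$ walks of length $2j$. Each walk gives an element
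$$\gamma_1\gamma_2^{-1}\cdots\gamma_{2j}^{-1}=a_1\,b_1b_2^{-1}\cdots b_{2j}^{-1}\,a_{2j}^{-1}\in\Lambda_r.$$
Elements with the same $(a,b)$ or the same $(b,c)$ are close. So we obtain $\gg X^{4j+1-8j\epsilon}$ distinct sequences $(a_1,b_1,\dots,b_{2j},a_{2j})$.

For $\|g\|\ll Y$ and $z,z'$ in a compact set we have $p_{\log Y}(z,gz')\gg Y^{-4}/\log Y$. Put $t=(j+\frac12)\log X$. The semigroup property gives
$$\nu_t(0)\gg X^{4j+1-8j\epsilon}\cdot X^{-4j-2-\epsilon}\ge X^{-2}.$$
But Lemma \ref{heat} gives $\nu_t(0)\ll\ell^{4r}X^{-4}$. This is a contradiction for large $r$.
\end{proof}

\subsection{Passing to characters}
Proposition \ref{realize} requires $\chi$ and $\chi'$ to be characters. If $p$ divides $|A_U|$, characters do not span the integral functions. We get around this by raising the conductor.

Let $v$ be a prime of degree one which splits in $L$ and does not divide $N\ell\ell'\ell_0$. Put $U_v'=1+\varpi_v^2\OO_v\subset T(F_v)=F_v^*$, and let $\tau_v\in T(F_v)$ be a uniformizer. The element $(R_v-\tau_v-\tau_v^{-1})K_{0,v}$ is the sum of the vertices at distance two from the origin which lie off the apartment of $T$. Their stabilizers in $U_v/U_v'$ have order prime to $p$. So this element is the norm, for $U_v/U_v'$, of an $\OO$-combination $\xi_v$ of vertices.

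For a finite set $Q$ of such primes let $U_Q\subset U$ be obtained by replacing $U_v$ with $U_v'$ for $v\in Q$. Define $c_Q,c_Q'$ as before, using $U_Q$ and inserting the $\xi_v$. For $U$-invariant $\chi$ we have
\begin{equation}\label{norm}
c_Q(\chi,\xi)=\prod_{v\in Q}(R_v-\tau_v-\tau_v^{-1})\,c(\chi,\xi),
\end{equation}
where $\tau_v$ translates $\chi$. The same holds for $c'$.

\begin{prop}\label{characters}
There are $L,Q,\xi,\xi'$, characters $\chi,\chi'$ of $T(\A_f)/U_Q$ and $t_0\in\T$ such that the images of the cycles in $H\otimes\Zp$ satisfy
$$\lk\bigl(t_0\,c_Q(\chi,\xi),\,c_Q'(\chi',\xi')\bigr)\ne0\quad\text{in }\overline\Q_p/\Zp.$$
On the pro-$\ell$ part of $T(F_\fl)$ the character $\chi$ is non-trivial and $\chi'$ is trivial.
\end{prop}

\begin{proof}
Take $L$ from Proposition \ref{generate}. Since $\lk$ is perfect, for some $\xi,\xi'$ the pairing $(t_0,\chi,\chi')\mapsto\lk(t_0c(\chi,\xi),c'(\chi',\xi'))$ on integral functions is non-zero.

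Let $A_p=\prod_{i=1}^b\Z/p^{n_i}$ be the $p$-part of $A_U$, so that $b\ll r$. The integral functions are a direct sum of blocks $\chi_1\cdot{\rm Fun}(A_p)$, indexed by the reductions $\overline\chi$ of characters $\chi_1$. The pairs of blocks $(\overline\chi,\overline\chi')$ on which the pairing is non-zero form a set stable under ${\rm Gal}(\overline k/k)$. Fix an orbit in this set.

The elements of $T(F_\fl)$ congruent to $1$ modulo $\fl^{r-1}$ permute each set of siblings transitively, so $\xi$ has average zero under them. On the other hand $T(F_\fl)$ fixes $\xi'$. This gives the last assertion of the proposition. Let $u$ generate the product of the pro-$\ell$ part of $T(F_\fl)$ and the pro-$\ell'$ part of $T(F_{\fl'})$. It also follows that $\overline\chi(u)$ has order $\ell^{r-1}$ and $\overline\chi'(u)$ has order $\ell'^{\,r-1}$.

Fix $n\ge1$. The group ${\rm Sel}=(T(F)\cap U\,T(\A_f)^{p^n})/T(F)^{p^n}$ has at most $b+1$ generators. As $p$ is odd, it embeds in $L(\mu_{p^n})^*/p^n$. By Kummer theory and Chebotarev's theorem there is a set $Q$ of at most $b+1$ primes such that ${\rm Sel}\to\prod_{v\in Q}T(F_v)/p^n$ is injective. We can also require that each $\tau_v$ has the same image as $u$ in the prime-to-$p$ part of $A_U$. The two conditions are compatible because $u$ comes from inertia at $\fl\fl'$ and so acts trivially on $\mu_{p^n}$.

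Suppose that $s\in T(\A_f)$ has $s^{p^n}\in aU_Q$ with $a\in T(F)$. Then $a$ lies in ${\rm Sel}$ and is a $p^n$-th power at $Q$. So $a=a_1^{p^n}$. Since $U$ has index prime to $p$ in the maximal compact subgroup, $s\in a_1U$. Thus the $p^n$-torsion of $A_{U_Q}$ dies in $A_U$. Hence $A_{U_Q}\to A_p$ lifts to $\prod_i\Z/p^{n_i+n}$.

For each $v\in Q$ the equation $\lambda(R_v)=\overline\chi(u)+\overline\chi(u)^{-1}$ holds for a proportion $O(\ell^{-r})$ of our orbit, and similarly for $\overline\chi'$. As $|Q|\ll r$, for large $r$ there is a pair of blocks on which all factors in (\ref{norm}) are invertible. Some pair has this property for infinitely many $n$.

On this pair, the linking of $c_Q$ and $c_Q'$ defines a measure on $(\prod_i\Z/p^{n_i+n})^2$. It takes values in a finite module of functionals on $\T$ which is independent of $n$, and its push-forward to $A_p^2$ is non-zero. A subsequence converges to a non-zero measure on $\Z_p^{2b}$. Evaluate it at a suitable $t_0$ and lift it to a bounded measure with values in a finite extension of $\Q_p$. The corresponding power series has Gauss norm greater than $1$.

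The Gauss norm is the supremum of the absolute values at characters of finite order. (Restrict to a one-parameter subgroup on which the norm does not drop, and use Weierstrass preparation.) So the limit measure is non-zero on some character. The same then holds for some finite $n$.
\end{proof}

\section{Arithmetic properties}\label{sarith}

\subsection{Eigensystems for $\GL_4$}
It may happen that the right side of (\ref{charpoly}) depends, for almost all $v$, only on the Frobenius class in some finite Galois extension of $F$. In that case fix such an extension $F_1$ containing $\mu_p$. Otherwise put $F_1=F$.

\begin{lem}\label{extract}
Let $\fq\nmid6p\ell_0$ be a prime of degree one which is unramified in $F_1$. Let $\mathcal M$ be the sum of the homology groups with coefficients in $\OO$ of finitely many locally symmetric spaces for $\GL_4$ and their Borel--Serre strata. Then $(1-e_\fq)\mathcal M$ is killed by a Hecke operator $\tilde t$ whose image lies in $\T_N\setminus\fm$.
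\end{lem}

\begin{proof}
Suppose not. By lying over, the pull-back under (\ref{satake}) of some twist $\lambda\otimes\psi$ occurs in $(1-e_\fq)\mathcal M$. Let $r$ be its four-dimensional Galois representation from Theorem \ref{scholze}, normalized as in (\ref{satake}). The central character is non-trivial on $1+\fq\OO_\fq$, so $\det r$ has order at least $5$ on inertia at $\fq$.

The existence of $r$ shows that we are in the first case of the definition of $F_1$. Write $\omega$ for the cyclotomic character. For $g\in G_F$ the eigenvalues of $r(g)$ are $\psi(g)\alpha_g$, $\psi(g)\beta_g$, $1$, $\omega(g)$, where $\{\alpha_g,\beta_g\}$ depends only on the image of $g$ in ${\rm Gal}(F_1/F)$. Hence $r|_{G_{F_1}}=\psi\oplus\psi\oplus1\oplus1$, and $\psi|_{G_{F_1}}$ has order at least $5$.

The two isotypic parts $r_1$ and $r_0$ are $G_F$-stable. Given $g$, choose $h\in G_{F_1}$ such that $r_1(gh)=\psi(h)r_1(g)$ has neither $1$ nor $\omega(g)$ as an eigenvalue. Then $r_0(g)=r_0(gh)$ has eigenvalues $1,\omega(g)$. So $r_1\otimes\psi^{-1}$ satisfies (\ref{charpoly}) for all $v\nmid N$, and $\lambda$ is Galois. This contradicts our assumption.
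\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $c=c_Q(\chi,\xi)$ and $c'=c_Q'(\chi',\xi')$ be as in Proposition \ref{characters}. We show that their linking numbers are nevertheless integral.

\emph{The lift of $c\times c'$.} Take $V=D$. Let $\varphi^0$ be the product of the characteristic functions of $K_{0,v}(1+N_0\OO_{D,v})$ for $v$ above $S$, of $\OO_{D,\fl}^*$ at $\fl$, and of $\OO_{D,v}$ elsewhere. Its restriction to $G(\A_f)$ is the characteristic function of $K_0$. To chains $\sigma\otimes gK_0\otimes m_1$ and $\sigma'\otimes g'K_0\otimes m_2$ we attach the weighted chain
$$(\sigma\times\sigma')\otimes P_{m_1,m_2}\otimes\varphi^0(g^{-1}xg').$$
Here $P_{m_1,m_2}\in\mathcal H_2$ extends the matrix coefficient $\langle xm_2,m_1\rangle$. Then $Z(1)$ is the diagonal, and intersection with it is the intersection pairing on $\Gamma_0\backslash\HH$ with coefficients in $M$.

Write $D=L\oplus Lj$, with $j$ a unit of $\OO_D$ above $p\ell\ell_0$. At these primes $\OO_D=\OO_L\oplus\OO_Lj$. Let $\varphi$ be the Schwartz function belonging to $\xi,\xi'$ and the $\xi_v$. At $\fl$ it is supported on non-integral elements of unit norm. As $L$ is inert there, both $Q(x_1)$ and $Q(x_2j)$ have negative valuation for $x=x_1+x_2j$ in the support. At $\overline\fl$ both are integral. A matrix computation gives
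$$P_{m,m'}(x_1+x_2j)=(\text{$p$-adic unit})\cdot P_L(x_1)P_L(x_2).$$

The torus $T\times T$ acts on $L\oplus Lj$ through $(s,s')\mapsto(s/s',ss')$, and the kernel and cokernel of this map on points are killed by $2$. So $\varphi$ is invariant under $U_1\times U_1\subset\SO(L)\times\SO(Lj)$ for a subgroup $U_1\subset U_Q$ of $2$-power index. It is an integral combination of products of regular $U_1$-invariant characteristic functions. The push-forward of $\chi\otimes\chi'$ is a $\Z[1/2]$-combination of characters $\mu\otimes\nu$ with $\mu\nu=\chi$ and $\nu/\mu=\chi'$. Both $\mu$ and $\nu$ are non-trivial on the pro-$\ell$ part of $T(F_\fl)$. Therefore
$$\theta(c\times c')=\sum_ib_i\,\theta\bigl(C(\mu_i,\varphi_i)\times C(\nu_i,\varphi_i')\bigr),\qquad b_i\in\Zp,$$
and Proposition \ref{realize} applies to all factors.

\emph{Transfer to $\GL_4$.} Apply Proposition \ref{realize} first to the second factors. Then apply it to the first factors, with a prime $\fq$ which is unramified in $F_1$ and for all data chosen so far. By Lemma \ref{product},
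\begin{equation}\label{compare}
\theta(c\times c')=\theta(C')+d\beta,\qquad\beta\text{ negligible}.
\end{equation}
Here $C'$ is a $\Zp$-combination of cycles $(\Sigma\times\Real_{>0}\times\Sigma'\times\Real_{>0})\otimes\varphi\otimes\varphi'$ for $V_4$, whose Schwartz functions are killed by $e_\fq$. We regard each of them as a cycle on a locally symmetric space for $\GL_4$ whose level at $\fl$ is pro-$\ell$, so that isotropy groups have order prime to $p$. We may replace $C'$ by $(1-e_\fq)C'$.

Modulo the centre, each of these cycles consists of two half-infinite cylinders over the compact cycle $\Sigma\times\Sigma'$. They run into the strata of the two parabolic subgroups with Levi factor $\GL_2\times\GL_2$. Let $\tilde t$ be as in Lemma \ref{extract}. Then $\tilde t(1-e_\fq)(\Sigma\times\Sigma')$ bounds an integral compact chain in each of the two strata. Subtracting the boundaries of the cylinders over these chains from $\tilde tC'$ leaves a cycle which is compact modulo the centre. After a second application of $\tilde t$ it bounds. So
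$$\tilde t^{\,2}C'=\partial W'$$
for a chain $W'$ \emph{with coefficients in} $\Zp$. Its terms are of the types (i) and (ii) of Section \ref{chains}. Indeed, regularity gives $x_1,x_2,y_1,y_2\ne0$ on the support of $\varphi\otimes\varphi'$, and the conditions in (i) and (ii) are stable under $\GL_4(\A_f)$ and under the parabolic subgroup respectively.

\emph{Comparison of linking numbers.} Multiplying by a further Hecke operator, we obtain $t\in\T_N\setminus\fm$ such that $t\theta(C')=\theta(\partial W')$ and $tH_1(\Gamma_0,M)\subset H$. Then $tc=\partial W_1$ for a chain $W_1$ with coefficients in $M\otimes\C$. Put $W=W_1\times c'$. By (\ref{compare}), with suitable signs the $1$-form
$$\phi=\theta(W)\pm\theta(W')\pm t\beta\ \in\ \Omega^1_4$$
is closed. By Lemma \ref{H1} there is a multiple $t'\in\T_N\setminus\fm$ of $t$ for which $t'\phi$ is exact.

Let $t_1\in\T_N$ be arbitrary. Then $a_1(t_1t'\phi,R)=0$ for all $R$. Let $R\to\infty$. The contribution of $\beta$ tends to zero. By (\ref{triangle}) the boundaries of the Hecke translates of $W$ and $W'$ avoid $Z(1)$. So Lemma \ref{thom} gives
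$$(t_1t'W_1)\cdot c'=\pm\,(\tilde t_1\tilde t'W')\cdot Z(1)\ \in\ \Zp.$$
Modulo $\Zp$ the left side is $\lk(t_1t'tc,c')$, computed on the images in $H\otimes\Zp$. The operator $t't$ is a unit in $\T$, and $\T_N$ still surjects onto $\T$ by the choice made in Section \ref{level}. Hence $\lk(t_0c,c')=0$ for all $t_0\in\T$. This contradicts Proposition \ref{characters}. So $\lambda$ is Galois, and Theorem \ref{main} is proved. \qed

\begin{rem}
The level at $p$ is arbitrary. By Hochschild--Serre, Theorem \ref{main} therefore also holds for non-neat $K$, for the cohomology with coefficients in any finite-dimensional smooth $\overline\F_p$-representation of $\prod_{v\mid p}K_v$, and for the torsion in the homology with coefficients in lattices in algebraic representations.
\end{rem}

\end{document}
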